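\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openq}[theorem]{Open Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\Solve}{\textsc{Solve}}
\newcommand{\Thin}{\textsc{Thin}}
\newcommand{\Release}{\textsc{Release}}

\title{Strongly Polynomial Minimum-Cost Flow\\ in Subcubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a strongly polynomial Las Vegas algorithm that computes a minimum-cost flow in a simple directed graph on $n$ nodes, with arbitrary real costs, capacities and demands, in expected time $n^{2.9+o(1)}$. The best published bound, due to Orlin (STOC 1988), is $\tO(n^4)$ on dense graphs, and no truly subcubic strongly polynomial algorithm has been published even for maximum flow.

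Random spanning trees reduce the problem to $\tO(n)$ flow computations with small integer costs, which still takes cubic time. The main contribution is a way to simulate $n^{0.1}$ of these computations in $n^{2+o(1)}$ time. We reroute most arcs through a few random centers, show that the resulting sparser instance is wrong about only a few arcs, and find those arcs without rereading the graph for each one.
\end{abstract}

\section{Introduction}

How much of the difficulty of a flow problem comes from the graph, and how much from the numbers written on it? Abboud, Krauthgamer and Trabelsi~\cite{AKT21} computed all-pairs maximum flows in unweighted simple graphs in $n^{2+o(1)}$ time. They asked whether the cubic barrier can also be broken with weights, and hypothesized that a single weighted maximum flow takes almost-linear time. For polynomially bounded integer weights both matters are now settled: maximum flow, minimum-cost flow~\cite{CKL22} and Gomory--Hu trees~\cite{AKL22,ALPS23} all take $m^{1+o(1)}$ time on graphs with $m$ edges.

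These algorithms slow down as the weights get longer, and for unrestricted weights the cubic barrier still stands. The standard notion here is a \emph{strongly polynomial} algorithm: its number of arithmetic operations and comparisons depends only on $n$ and $m$, and on rational inputs its numbers have polynomial length. We study the most general of the basic single-commodity problems, minimum-cost flow. Tardos~\cite{Tar85} gave the first strongly polynomial algorithm for it, and the record dates from 1988.

\begin{theorem}[Orlin~\cite{Orl93}]
A minimum-cost flow in a graph with $n$ nodes, $m$ arcs, and real costs, capacities and demands can be computed in strongly polynomial time $O(m\log n\,(m+n\log n))$.
\end{theorem}

On dense graphs this is quartic. For the special case of maximum flow the bound is $O(mn)$~\cite{KRT94,Orl13}, and Dadush, Orlin, Sidford and V\'egh~\cite{DOSV26} list a polynomial improvement on it as a long-standing open problem. Distances have fared better. The cubic barrier has been broken for shortest paths with negative real weights~\cite{Fin24}, and recently for all-pairs shortest paths with polynomially bounded integer weights~\cite{AV26}.

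\begin{openq}\label{oq:main}
Can flows with arbitrary weights be computed in $O(n^{3-\eps})$ time, for a fixed $\eps>0$?
\end{openq}

\paragraph{Main Result}
The answer is positive, even when all three kinds of data are arbitrary at once. We call a directed graph \emph{simple} if it has no loops and at most one arc for each ordered pair of nodes.

\begin{theorem}\label{thm:main}
There is a strongly polynomial Las Vegas algorithm that computes a minimum-cost flow in a simple directed graph on $n$ nodes, with real costs, capacities and demands, in expected time $n^{2.9+o(1)}$.
\end{theorem}

The same bound follows for the assignment and transportation problems with real data, with or without arc capacities. We have not tried to optimize the exponent.

\paragraph{Small Costs}
The algorithm needs a fast subroutine for the case where the costs are small integers. We prove the following in Section~\ref{sec:oracle}.

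\begin{theorem}\label{thm:oracle}
Given an $m$-arc instance with real capacities and demands and with integer costs of magnitude $m^{O(1)}$, one can compute an optimal flow and integral optimal potentials, or detect infeasibility, in expected strongly polynomial time $m^{1+o(1)}$.
\end{theorem}

This subroutine does not by itself break the barrier for general costs. We can reduce the general problem to $\tO(n)$ calls to it (Lemma~\ref{lem:trees}), but these calls are sequential and each reads the whole graph. The situation resembles that of the Gomory--Hu algorithm~\cite{GH61}, which stays cubic however fast one maximum flow is.

\subsection{Prior Work}

\paragraph{Strongly Polynomial Flows}
The classical algorithms make progress in one of two ways. They either find an arc whose reduced cost is so large that its flow can be fixed~\cite{Tar85,GT88}, or find an arc whose flow is so large that it can be contracted~\cite{Orl93}. Our main algorithm follows the first approach, phrased in terms of $\eps$-optimality~\cite{GT90}, and Theorem~\ref{thm:oracle} follows the second. The closest recent work is~\cite{DOSV26}, which extends~\cite{Orl13}. It uses almost-linear integer flow algorithms to speed up real maximum flow on networks with few capacitated arcs or small treewidth. It does not treat costs.

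\paragraph{Dynamic Interior Point Methods}
Theorem~\ref{thm:oracle} uses the method of~\cite{CKL22,BLS23} and the min-ratio cycle data structure of Chen, Kyng, Liu, Meierhans and Probst Gutenberg~\cite{CKL24}. The idea of keeping one interior point alive while heavy arcs are contracted comes from their algorithm for incremental strongly connected components. We add a way to scale up many demands simultaneously, which adapts the averaging step of Frank and Wolfe~\cite{FW56}.

\subsection{Technical Overview}

\subsubsection{The Simplest Hard Case: Arcs Between Deviators}

A spanning tree yields a guess for the optimal node potentials, namely those that make all its arcs tight. If the tree is random, then finding its $K$ worst arcs lets us fix enough arcs to shrink the number of spanning trees by a factor of about $2^K$. Thus $\tO(n/K)$ such \emph{phases} suffice, and our goal is to implement one in $n^{2+o(1)}$ time for $K=n^{0.1}$.

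As in~\cite{AKT21}, we exploit the fact that few high-degree nodes can behave differently from their surroundings. Attach each high-degree node to a random center by one arc. At the precision $\eta$ relevant to the phase, this arc predicts the node's potential correctly, except at $K$ \emph{deviators}. Now replace most arcs by two-arc paths through the centers, and merge parallel arcs. The resulting \emph{model} has $\tO(n^{1.7})$ arcs, so we can afford to solve it many times. It errs only on arcs that join two deviators, which we call \emph{links}.

There are at most $K^2$ links, but they may reveal themselves one at a time, since restoring one changes the flow and exposes the next. Reading the graph once per link would cost more than the phase saves.

\subsubsection{Finding the Links by a Sweep}

The error in the model's flow is bounded in terms of the largest capacity of a missing link. This suggests going over the arcs by decreasing capacity. We test a whole range of arcs at once, recurse only if the test fails, and afterwards keep only a small set of arcs from the range. Each failure is charged to a link. Each time arcs are discarded some precision is lost, but the recursion is arranged so that only $O(\log n)$ of these losses compound.

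\subsubsection{Finding the Scale using Watched Arcs}

The sweep must know $\eta$. This number may result from cancellations among the costs, and a binary search over its exponent is not strongly polynomial. A different procedure therefore first locates $\eta$ up to a factor $n^{O(K)}$. A link forces two arcs of the model to be nearly at their bounds. Every input arc watches one of its two, and is inspected only when that one is nearly at its bound; it then switches to the other. This is reminiscent of watched literals in SAT solvers~\cite{MMZ01}. When the residual capacities are estimated at a central flow, almost every switch agrees with the unknown optimal flow. This bounds the total number of inspections.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flows and Potentials}

An instance is a directed graph with finite capacities $u>0$, costs $c$ and demands $b$. (If the optimum is finite, infinite capacities can be replaced by a large number.) A \emph{flow} is a vector $0\le x\le u$. Its vector of net inflows is $Bx$, and it is \emph{feasible} if $Bx=b$. Given potentials $y$, the reduced cost of $e=(p,q)$ is $c^y_e=c_e+y_p-y_q$. We write $\|y\|=\max_v y_v-\min_v y_v$.

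Each arc has two \emph{directions}. The forward one has residual $u_e-x_e$ and reduced cost $c^y_e$, and the backward one has residual $x_e$ and reduced cost $-c^y_e$. A flow \emph{$\eps$-agrees} with $y$ if every direction of positive residual has reduced cost at least $-\eps$. Let $\F(y,\eps)$ be the set of feasible flows that $\eps$-agree with $y$. We call $y$ \emph{$\eps$-optimal} if this set is nonempty. Decompositions of a difference of flows are always conformal, and into simple paths and cycles.

\subsection{Demand Perturbation}

Add a root node, joined to and from every node by arcs of sufficiently large capacity and cost. The instance becomes feasible, and an optimal flow avoids the new arcs if the original instance was feasible. From now on $n$ counts the root.

Add $\iota>0$ to the demand of every other node, and balance this at the root. We treat $\iota$ symbolically, as smaller than every positive number encountered, and set it to $0$ at the end. The instance is now \emph{nondegenerate}: in every feasible flow, every cut has an arc that is strictly between its bounds. Indeed, the demand of a nonempty proper node set involves $\iota$ and the capacities do not. For the same reason, the instance stays nondegenerate when arcs are fixed at their bounds, and the models of Section~\ref{sec:model} are nondegenerate. The next lemma is a form of Tardos's proximity theorem.

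\begin{lemma}\label{lem:prox}
In a nondegenerate instance with optimal potentials $y^*$, every $\eps$-optimal $y$ satisfies $\|y-y^*\|\le n\eps$. Conversely, every $y$ is $\|y-y^*\|$-optimal.
\end{lemma}

\begin{proof}
An optimal flow $x^*$ witnesses the converse. For the first statement, suppose it fails and let $x\in\F(y,\eps)$. The values of $y^*-y$ have a gap larger than $\eps$; let $S$ be the set of nodes below it. Consider a direction leaving $S$. Either its $y^*$-reduced cost is negative and $x^*$ saturates it, or its $y$-reduced cost exceeds $\eps$ and $x$ saturates its opposite. In both cases $x$ sends no more out of $S$ along this arc than $x^*$ does. The totals are equal, so the two flows coincide on the cut and are at their bounds there. This contradicts nondegeneracy.
\end{proof}

Hence $y^*$ is unique up to a shift, and we write $s^*=c^{y^*}$. By nondegeneracy, the arcs with $s^*_e=0$ connect all nodes.

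\subsection{Refining Potentials}

Throughout Sections~\ref{sec:prelim}--\ref{sec:main} we set $P=20n$.

\begin{lemma}\label{lem:refine}
Given potentials $y$ for any feasible instance with $m\ge n-1$ arcs, each of the following takes expected time $m^{1+o(1)}$.
\begin{enumerate}
\item[(a)] Given $\eps$, find a flow $x$ that $\eps$-agrees with $y$ and minimizes $\|Bx-b\|_1$.
\item[(b)] Find the least $\eps$ for which $y$ is $\eps$-optimal.
\item[(c)] \emph{(Refinement.)} Given $\eps$ for which $y$ is $\eps$-optimal, find $y'$ and a flow in $\F(y',\eps/P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), fix the arcs with $|c^y_e|>\eps$ and compute a maximum flow by Theorem~\ref{thm:oracle}. For (b), use binary search over $0$ and the values $|c^y_e|$.

For (c) we may assume $\eps>0$. Round $Pc^y_e/\eps$ toward zero to an integer, and clip it to $\pm(n+1)P$. This takes $O(\log n)$ comparisons per arc. Theorem~\ref{thm:oracle} gives an optimal pair $x,\hat y$ for the rounded costs. Let $x^0\in\F(y,\eps)$. Every direction used by $x-x^0$ has rounded cost at least $-P$. A cycle of $x-x^0$ through a clipped arc would therefore have positive cost, contradicting the optimality of $x$. So on a clipped arc, the only direction of positive residual is the one whose cost was lowered. Thus $x$ $(\eps/P)$-agrees with $y'=y+(\eps/P)\hat y$.
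\end{proof}

\subsection{Random Spanning Trees}

Spanning trees and degrees refer to the underlying undirected multigraph. A uniformly random spanning tree can be sampled in expected time $m^{1+o(1)}$~\cite{Sch18}.

\begin{lemma}\label{lem:trees}
Given a feasible nondegenerate $m$-arc instance, a spanning tree $T$ and $k\ge1$, one can compute a number $\eps$ and $\eps$-optimal potentials in expected time $km^{1+o(1)}$. If at most $k$ arcs of $T$ have $|s^*_e|>\tau$, then $\eps\le\tau$ with high probability. The algorithm is not given $\tau$.
\end{lemma}

\begin{proof}
Maintain a set $H$ of arcs, initially all of them. Let $\mathcal S$ be the set of spanning trees of $H$ that contain $T\cap H$. In each round, sample $T'\in\mathcal S$ uniformly, and let $y$ make the reduced costs on $T'$ zero. Find the least $\eps$ for which $y$ is $\eps$-optimal, and stop if $\eps=0$. Otherwise refine twice, updating $y$ and $\eps$, and remove from $H$ all arcs with $|c^y_e|>2n\eps$. After $O(k\log m)$ rounds, return the result with the least $\eps$.

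Let $\tau'=\max_{e\in T'}|s^*_e|$. By Lemma~\ref{lem:prox}, the round ends with $\eps\le n\tau'/P^2$. By the same lemma it removes every arc with $|s^*_e|\ge\tau'$, and only arcs with $|s^*_e|>n\eps$. In particular $H$ stays connected, so $|\mathcal S|\ge1$.

As long as every round has $\eps>\tau$, at most $k$ arcs of $T$ are removed. Initially $|\mathcal S|=1$. A round that removes $j$ arcs of $T$ multiplies $|\mathcal S|$ by at most $m^j$, since exchanging these arcs into a new member of $\mathcal S$ gives an old member. A round with $j=0$ keeps only trees whose largest $|s^*_e|$ is smaller than that of $T'$, so it halves $|\mathcal S|$ with probability at least $1/2$. There can be at most $k\log_2 m$ halvings, and the lemma follows by a Chernoff bound.
\end{proof}

With $k=n$ and $\tau=0$, this solves the problem in time $nm^{1+o(1)}$, which is the bound we have to beat.

\subsection{Estimating Residuals}

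In the \emph{standard form} of an instance, each arc $e=(p,q)$ becomes a node of demand $u_e$, entered by uncapacitated arcs from $p$ and from $q$, and $b_q$ decreases by $u_e$. The flows on the two new arcs are $x_e$ and $u_e-x_e$, the two residuals of $e$.

\begin{lemma}\label{lem:center}
Given an $m$-arc instance, a nonempty $\F(y,\eps)$ and a set of $S$ directions, one can compute in expected time $m^{1+o(1)}$ numbers $\rho_d\ge0$ for these directions such that, with $r_d(x)$ denoting the residual and $0/0=0$:
\begin{enumerate}
\item[(a)] for each $d$, some $x\in\F(y,\eps)$ has $r_d(x)\ge\rho_d$;
\item[(b)] every $x\in\F(y,\eps)$ has $\sum_d r_d(x)/\rho_d\le 6S$.
\end{enumerate}
\end{lemma}

\begin{proof}
On arcs with $|c^y_e|>\eps$ the residuals are constant, and we let $\rho_d$ be that constant. Put the remaining arcs in standard form $\{z\ge0: Bz=b'\}$, with fewer than $m'=O(m)$ arcs, and mark the arcs that represent the given directions. Find a feasible $z^0$.

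For $w>0$, consider the graph of all arcs together with the reverses of those with $z^0_e\ge w$. Let $\tau_e$ be the largest $w$ for which the ends of $e$ are strongly connected in this graph, or $0$ if there is none. All these values can be computed in $O(m\log m)$ time~\cite{Tar83}. We have $z^0_e\le\tau_e$, and some feasible $z$ has $z_e\ge\tau_e$. Every cycle of $z-z^0$ through $e$ decreases an arc $f$ with $z^0_f\le\tau_e$, so every feasible $z$ has $z_e\le m'\tau_e$. Set $\rho_e=0$ if $\tau_e=0$.

Greedily group the other marked arcs into classes with $\tau_e\in[w,2w)$, for disjoint such intervals. For each class form a minor, by deleting the arcs with $\tau_e<w/m'^2$ and contracting those with $\tau_e>2m'w$. Each arc appears in $O(\log m)$ minors. Let $\phi$ be the concave function that has slope $2^{-i}$ on $[(2^i-1)w,(2^{i+1}-1)w]$ for $0\le i\le\log_2(4m')$, and slope $0$ afterwards. Among the nonnegative vectors on the minor that differ from $z^0$ by a circulation, find $\bar z$ maximizing $\sum\phi(\bar z_e)$ over the class. With one parallel arc per slope, Theorem~\ref{thm:oracle} does this. Set $\rho_e=\max\{w,\min\{\bar z_e,2m'w\}\}$.

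For (a), the value $w\le\tau_e$ is attainable. Moreover, cycles of $\bar z-z^0$ of total value at most $2m'w$ extend through the contracted parts, since these are strongly connected at a threshold above $2m'w$.

For (b), take a feasible $z$, and drop from $z-z^0$ the cycles that use deleted arcs. Their total value is at most $w$. This gives a vector $z'$ that is feasible in the minor, with $z_e\le z'_e+w$. By optimality there are supergradients $\phi'_e$ at $\bar z_e$ with $\sum\phi'_e z'_e\le\sum\phi'_e\bar z_e$, and each term on the right is at most $2w$. If $\bar z_e<2m'w$ then $\phi'_e\ge w/(2\rho_e)$, and otherwise $z_e\le\rho_e$. Hence $\sum z_e/\rho_e$ is at most $6$ times the size of the class.
\end{proof}

\section{Structural Results for the Sparse Model}\label{sec:model}

This section describes the objects used in one phase. Let $G$ be a simple, feasible, nondegenerate instance, and fix an optimal pair $x^*,y^*$ for the analysis. Set
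\[
K=\lceil n^{1/10}\rceil,\qquad g=K^3,\qquad L=40K,\qquad N=n^{1.7}.
\]
Give each arc $e=(p,q)$ the weight
\[
\pi_e=\Pr[e\text{ is in a uniform spanning tree}]+\frac1{\deg p}+\frac1{\deg q}+\frac1n .
\]
Let $\eta\ge0$ be the least number such that the arcs with $|s^*_e|>\eta$ have total weight less than $K/20$. Call these arcs \emph{bad}. The algorithm does not know $\eta$.

\paragraph{Sampling}
Draw a uniform spanning tree $T$ and a uniform order of the nodes. The first $g$ nodes are \emph{centers}. A non-center $v$ is \emph{attached} if its first neighbor $a(v)$ is a center. It then picks an arc between itself and $a(v)$. Let $\gamma(v)$ be the value of $y_v-y_{a(v)}$ that makes the reduced cost of this arc zero, and put
\[
\delta(v)=y^*_v-y^*_{a(v)}-\gamma(v).
\]
An attached node is a \emph{deviator} if its chosen arc is bad, that is, if $|\delta(v)|>\eta$.

A node $v$ picks any given arc with probability at most $2/\deg v$. By Markov's inequality and a union bound, the following hold together with probability at least $3/4$: the tree $T$ has at most $K$ bad arcs, there are at most $K$ deviators, and every unattached non-center has degree $O(n\log n/g)$. We assume this event until Section~\ref{sec:phases}.

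\paragraph{The Model}
For centers $a,a'$, the \emph{block} $(a,a')$ consists of the arcs $e=(p,q)$ between attached nodes with $a(p)=a$ and $a(q)=a'$. The \emph{offset} of such an arc is $o_e=c_e+\gamma(p)-\gamma(q)$, so that
\begin{equation}\label{eq:offset}
s^*_e=(o_e+y^*_a-y^*_{a'})+\delta(p)-\delta(q).
\end{equation}
Let $X_0$ consist of $T$, the arcs that belong to no block, and the $3nK$ arcs of largest offset and the $3nK$ of smallest offset in each block. Then $|X_0|=O(ng+n^2\log n/g+g^2nK)=\tO(N)$.

Fewer than $3nK$ arcs are bad or touch a deviator. By~\eqref{eq:offset}, every other arc of block $(a,a')$ satisfies
\begin{equation}\label{eq:small}
|o_e+y^*_a-y^*_{a'}|\le3\eta .
\end{equation}
The offset of an arc outside $X_0$ lies between the offsets of two such arcs of its block. Hence~\eqref{eq:small} holds for every $e\notin X_0$. Let $o_{aa'}$ be the offset of an arbitrary arc of the block outside $X_0$.

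\begin{definition}[Model]
Let $X\supseteq X_0$, and call the arcs outside $X$ \emph{hidden}. The model $G_X$ is obtained from $G$ by replacing each hidden arc $e=(p,q)$ of block $(a,a')$ by two \emph{star arcs} of capacity $u_e$: the arc $e'=(p,a)$ of cost $-\gamma(p)$, and the arc $e''=(a,q)$ of cost $o_{aa'}+\gamma(q)$. Parallel star arcs have equal costs, and are merged by adding their capacities.
\end{definition}

There are at most $2ng$ star arcs. Each touches a center, so a simple cycle uses at most $2g$ of them. Rerouting $x^*$ along the star arcs gives a feasible flow $x^\circ$ of $G_X$. In a model, $s^*$ still denotes the reduced costs under the optimal potentials $y^*$ of $G$. By~\eqref{eq:small},
\begin{equation}\label{eq:stars}
s^*_{e'}=\delta(p),\qquad |s^*_{e''}+\delta(q)|\le3\eta,\qquad |c_e-c_{e'}-c_{e''}|\le6\eta .
\end{equation}

\begin{definition}[Level, Link]
The \emph{level} of $e\notin X_0$ is $\min\{|s^*_{e'}|,|s^*_{e''}|\}$ if $s^*_{e'}$ and $s^*_{e''}$ have opposite signs, and $0$ otherwise. A \emph{link} is an arc of level greater than $6\eta$. Let $\Lambda(X)$ be the largest level of a hidden arc, and let $w_X(\theta)$ be the largest capacity of a hidden arc of level greater than $\theta$. An empty maximum is $0$.
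\end{definition}

By~\eqref{eq:stars}, both ends of a link are deviators, so there are at most $K^2$ links. Moreover, the level of a link is within a factor $2$ of $|\delta(v)|$ for some deviator $v$. The next lemma says that links are the only source of error.

\begin{lemma}\label{lem:compare}
Let $\theta\ge6\eta$ and $\xi=K^2w_X(\theta)$. In $G_X$, the directions of $y^*$-reduced cost less than $-2\theta$ have total residual at most $\xi$ under $x^\circ$. Furthermore, if a flow $x$ of $G_X$ $\theta$-agrees with some $y$ and $\|Bx-b\|_1\le\nu$, then:
\begin{enumerate}
\item[(a)] There is a flow $x'$ with $Bx'=Bx$ that $3n\theta$-agrees with $y$, such that $x^\circ-x'$ is a sum of simple paths and cycles of total value at most $\xi+\nu$.
\item[(b)] At every node, the incident directions of $y^*$-reduced cost less than $-3n\theta$ have total residual at most $3\xi+2\nu$ under $x$.
\end{enumerate}
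\end{lemma}

\begin{proof}
Call a direction \emph{exceptional} if its $y^*$-reduced cost is less than $-2\theta$. On arcs of $X$, exceptional directions have no residual under $x^\circ$, because $x^*$ is optimal. Suppose a hidden arc $e$ contributes to the residual of an exceptional forward direction of $e'$ or $e''$. Then $x^*_e<u_e$, so $s^*_e\ge0$. By~\eqref{eq:stars}, the other star arc of $e$ has reduced cost greater than $2\theta-6\eta\ge\theta$. So $e$ has level greater than $\theta$. Backward directions are symmetric. Such an arc contributes $u_e-x^*_e$ to one direction and $x^*_e$ to another, which proves the first statement.

Decompose $x^\circ-x$. Call a cycle \emph{regular} if its reverse uses no exceptional direction. The paths and the other cycles have total value at most $\xi+\nu$. Each direction on a regular cycle has $y$-reduced cost at least $-\theta$ and $y^*$-reduced cost at most $2\theta$. Both kinds of reduced cost sum to the cost of the cycle, which therefore lies in $[-n\theta,2n\theta]$. It follows that every arc $f$ of a regular cycle has $|c^y_f|\le3n\theta$ and $|s^*_f|\le3n\theta$.

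For (a), add the regular cycles to $x$. For (b), the directions in question are exceptional, no regular cycle uses their arcs, and every other path or cycle uses at most two arcs at the node.
\end{proof}

Let $\Solve(X)$ be the procedure that applies Lemma~\ref{lem:trees} to $G_X$, $T$ and $k=K$, and then refines $3L$ times. If $|X|=\tO(N)$, it takes expected time $KN^{1+o(1)}$.

\begin{lemma}\label{lem:solve}
Let $\lambda=\max\{\Lambda(X),\eta\}$. With high probability, $\Solve(X)$ returns $y$ and $\eps$ such that $y$ is $\eps$-optimal in $G_X$, $\eps\le P^{1-3L}\lambda$, and $\|y-y^*\|\le P\lambda$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compare} with $\theta=6\lambda$, the potentials $y^*$ are $12\lambda$-optimal in $G_X$. By Lemma~\ref{lem:prox} they are within $12n\lambda$ of the optimal potentials of $G_X$. Hence Lemma~\ref{lem:trees} applies with $\tau=P\lambda$, which bounds $\eps$. Finally, $\|y-y^*\|\le12n\lambda+n\eps\le P\lambda$.
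\end{proof}

Below we assume that every call to $\Solve$ has this guarantee.

\section{Minimum-Cost Flow in Subcubic Time}\label{sec:main}

\subsection{Finding the Scale}

\begin{theorem}\label{thm:scale}
In expected time $n^{2+o(1)}$ one can find a set $X_1\supseteq X_0$ of $\tO(N)$ arcs such that $\Lambda(X_1)\le P^{2L}\eta$ with high probability.
\end{theorem}

Each hidden arc $e$ has two \emph{pairs} of directions: forward $e'$ with backward $e''$, and backward $e'$ with forward $e''$. Every pair \emph{watches} one of its two directions, initially an arbitrary one. Given numbers $\rho_d$ for the directions of the star arcs, a pair of $e$ is \emph{listed} if its watched direction has $\rho_d\le3K^2u_e$. It is \emph{flagged} if both its directions do. Set
\[
M=\lceil n^2/K^2\rceil,\qquad Z=160K^2ng,
\]
so that $M\ge4Z$ for large $n$. A \emph{scan} goes through the listed pairs by non-increasing capacity, and stops early once it has seen $M$ pairs or $Z$ flagged pairs. With a heap at each direction, this takes $\tO(M)$ time. Let $\rho^\theta$ be the estimates of Lemma~\ref{lem:center} for the star directions and $\F(y,\theta)$ in the current model. Call $\theta$ \emph{light} if the scan with $\rho^\theta$ does not stop early.

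\paragraph{The Algorithm}
Start with $X=X_0$ and repeat the following $O(K^2\log n)$ times.
\begin{enumerate}
\item Let $(y,\eps)=\Solve(X)$. The \emph{candidates} are $\theta_0=P^{L+1}\eps$, the values $|c^y_f|>\theta_0$ of arcs $f$ of $G_X$, and a sentinel larger than all of these and than $n\|c\|_\infty$.
\item Treating the sentinel as light, use binary search to find a light candidate $\theta_1$ such that either $\theta_1=\theta_0$, or the next smaller candidate $\theta_2$ is not light.
\item\label{step:light} Unless $\theta_1$ is the sentinel, scan with $\rho^{\theta_1}$.
\item\label{step:deep} Unless $\theta_1=\theta_0$, let $\theta=\theta_1P^{-j}$ for a uniform $j\in\{1,\dots,L\}$, and scan with $\min\{\rho^{\theta},\rho^{\theta_2}\}$. Every pair seen in this scan switches its watched direction.
\item Add to $X$ the arcs of the flagged pairs seen in Steps~\ref{step:light} and~\ref{step:deep}.
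\end{enumerate}

\paragraph{Running-Time Analysis}
Each iteration adds at most $2Z$ arcs, so $|X|\le|X_0|+\tO(K^4ng)=\tO(N)$. An iteration takes expected time $KN^{1+o(1)}+\tO(M)=n^{1.8+o(1)}$, and there are $\tO(n^{0.2})$ iterations.

\paragraph{Correctness}
Under $x^\circ$, a hidden arc $e$ contributes a total of $u_e$ to the residuals of the two directions of a pair. Call a direction of the pair \emph{right} if it receives at least $u_e/2$. The pair is \emph{wrong} if its watched direction is not right. After a wrong pair switches, it is no longer wrong.

Call $\theta>0$ \emph{good} if $\theta\ge6P\eta$ and no link has level in $(\theta/P,P\theta]$. The levels of the links lie within a factor $2$ of $K$ values. So in a geometric sequence of ratio $P$, at most $3K$ of the terms that are at least $6P\eta$ fail to be good.

\begin{claim}\label{cl:good}
Let $\theta$ be good and $w=w_X(\theta)$.
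\begin{enumerate}
\item[(a)] If $w>0$ and $\eps\le\theta'\le\theta$, then $\rho^{\theta'}$ flags a pair of a hidden link of capacity $w$.
\item[(b)] If $\theta$ is the value chosen in Step~\ref{step:deep}, then in that step fewer than $Z$ pairs of capacity at least $w$ are flagged, or are listed without being wrong.
\end{enumerate}
\end{claim}

\begin{proof}
For (a), take a hidden arc of capacity $w$ and level greater than $\theta$, hence greater than $P\theta$. In one of its pairs, both directions have $y^*$-reduced cost less than $-P\theta$. By Lemma~\ref{lem:compare}(b), their residuals are at most $3K^2w$ in every flow of $\F(y,\theta)\supseteq\F(y,\theta')$. Now use Lemma~\ref{lem:center}(a).

For (b), we have $\theta/P\ge\eps$ and $w_X(\theta/P)=w$. Lemma~\ref{lem:compare}(a), applied with $\theta/P$, gives $x'\in\F(y,\theta)$ that is within $K^2w$ of $x^\circ$ on every arc. No value $|c^y_f|$ lies strictly between $\theta_2$ and $\theta_1$, so also $x'\in\F(y,\theta_2)$. There are at most $4ng$ star directions. By Lemma~\ref{lem:center}(b), the vector $\rho=\min\{\rho^\theta,\rho^{\theta_2}\}$ therefore satisfies $\sum_d r_d(x')/\rho_d\le48ng$.

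Every pair that we are counting has a right direction $d$ with $u_e\ge\max\{w,\rho_d/(3K^2)\}$. It contributes at least $u_e/2$ to $r_d(x^\circ)\le r_d(x')+K^2w$. So one direction $d$ accounts for at most $6K^2r_d(x')/\rho_d+2K^2$ pairs. Lemma~\ref{lem:center}(b) was applied with $S\le 2n(g+1)$, which for large $n$ is at most $2.1ng$. With this value of $S$ the total is at most $6K^2\cdot12S+2K^2S=74K^2S<Z$.
\end{proof}

Let $\Psi$ be the number of wrong pairs divided by $M$, plus twice the number of hidden links. Initially $\Psi\le4K^2$, and an iteration raises it by at most $1$. Consider an iteration that starts with $\Lambda:=\Lambda(X)>P^{2L}\eta$. By Lemma~\ref{lem:solve}, $\theta_0\le\Lambda P^{-4K}$. Also $\Lambda\le\max_v|\delta(v)|\le n\|c\|_\infty$. There are two cases.

\begin{itemize}
\item $\theta_1\le\Lambda P^{-4K}$. Then $\theta_1$ is not the sentinel, and one of the values $\Lambda P^{-j}$ with $1\le j\le4K$ is good. Apply Claim~\ref{cl:good}(a) to that value, with $\theta'=\theta_1$. Since $\theta_1$ is light, Step~\ref{step:light} finds a link, and $\Psi$ drops by at least $1$.

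\item $\theta_1>\Lambda P^{-4K}$. Then Step~\ref{step:deep} is executed, and its $\theta$ is good with probability at least $1-3K/L>0.9$. Suppose it is. If the scan finds a link, then $\Psi$ drops by at least $1$. Otherwise, by Claim~\ref{cl:good}(a), it sees only pairs of capacity at least $w_X(\theta)$. It stops early, because $\theta_2$ is not light. By Claim~\ref{cl:good}(b) it must have seen $M$ pairs, of which at least $M-Z$ were wrong. So $\Psi$ drops by at least $(M-2Z)/M\ge1/2$.
\end{itemize}

Since $\Psi\ge0$, a Chernoff bound shows that with high probability there are only $O(K^2\log n)$ such iterations. As $\Lambda(X)$ never increases, Theorem~\ref{thm:scale} follows.

\subsection{Finding the Links at a Known Scale}

\begin{theorem}\label{thm:sweep}
Given $X_1$ as in Theorem~\ref{thm:scale} and a number $\zeta>0$, there is an algorithm of expected time $n^{2+o(1)}$ that either aborts or returns a set $Y$ of $\tO(N)$ arcs. If $\zeta\ge6\eta$, then it does not abort, and $\Lambda(X_1\cup Y)\le P\zeta$.
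\end{theorem}

Sort the arcs outside $X_1$ by non-increasing capacity. For an interval $R$ of this list, let $w_R$ be its smallest capacity. Set
\[
h=\lceil2\log_2n\rceil,\qquad \zeta_i=P^i\zeta,\qquad \Delta=24gK^2.
\]

\paragraph{The Algorithm}
We keep a global set $\bar X$ and the potentials $y$ returned by $\Solve(\bar X)$, starting with $\bar X=X_1$. The output is $\Thin(R,X_1,0)$, where $R$ is the whole list. Procedure $\Thin(R,X,i)$ works as follows.
\begin{enumerate}
\item\label{step:try} In the model $G_{X\cup\bar X\cup R}$, look for a flow $x$ that $\zeta_{h+3}$-agrees with $y$ and has $\|Bx-b\|_1\le4gK^2w_R$.
\item If there is none, we say that the call \emph{splits}, and do the following.
\begin{enumerate}
\item If $|R|=1$, set $Y_1=Y_2=R$. Otherwise halve $R$ into $R_1,R_2$, and compute $Y_1=\Thin(R_1,X,i)$ and then $Y_2=\Thin(R_2,X\cup Y_1,i+1)$.
\item Set $\bar X=X\cup Y_1\cup Y_2$ and recompute $y$ by $\Solve(\bar X)$.
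\item Repeat Step~\ref{step:try}, and abort if it fails again.
\end{enumerate}
\item\label{step:ref} Regarding $Bx$ as the demand vector, refine until the flow $\zeta_i$-agrees with some potentials. The global $y$ is not changed.
\item\label{step:out} Orient each $e\in R$ in a direction whose residual under this flow is at least $u_e/2$. In this orientation of $R$, return the arcs whose tail has out-degree at most $\Delta$ or whose head has in-degree at most $\Delta$.
\end{enumerate}
We also abort if more than $K^2(h+1)$ calls split.

\paragraph{Running-Time Analysis}
A call returns at most $2n\Delta=O(n^{1.5})$ arcs, and the recursion depth is at most $h$. Hence $X$ and $\bar X$ always have $\tO(N)$ arcs. There are $\tO(K^2)$ calls, and the intervals at any one depth are disjoint. Apart from $\Solve$ and the recursion, a call takes time $(N+|R|)^{1+o(1)}$. This includes building its model, by subtracting from the star capacities of $G_{X_1}$. The total is $(K^3N+n^2)^{1+o(1)}=n^{2+o(1)}$.

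\paragraph{Correctness}
Assume $\zeta\ge6\eta$. By Lemma~\ref{lem:solve} and Theorem~\ref{thm:scale}, $y$ is always $\eta$-optimal in $G_{\bar X}$.

\begin{claim}\label{cl:try}
If $w_{\bar X}(\zeta_{h+2})\le w_R$, then Step~\ref{step:try} succeeds.
\end{claim}

\begin{proof}
Let $\theta=\zeta_{h+2}$. Lemma~\ref{lem:compare}(a) gives a feasible flow $x'$ of $G_{\bar X}$ that $3n\theta$-agrees with $y$ and differs from $x^\circ$ by cycles of total value at most $K^2w_R$. Summing over the star arcs,
\[
\sum_f|x'_f-x^\circ_f|\le2gK^2w_R .
\]
Divide each $x'_f$ into shares $x_{f,e}\in[0,u_e]$, one for each hidden arc $e$ merged into $f$, so that $\sum_e|x_{f,e}-x^*_e|=|x'_f-x^\circ_f|$. If $x'_f$ is at a bound, then all its shares are at the same bound.

Define $x$ in the larger model as follows. Arcs of $\bar X$ keep their flow, and star arcs keep the shares of the arcs that remain hidden. An arc $e$ that is no longer hidden gets one of its two shares. If $|c^y_e|>P\theta$, then by~\eqref{eq:stars} one of $e',e''$ has a reduced cost of the same sign and of magnitude greater than $3n\theta$, and we choose that share. Thus $x$ $P\theta$-agrees with $y$. Each arc that is no longer hidden adds at most $2|x_{e',e}-x_{e'',e}|$ to $\|Bx-b\|_1$, for a total of at most $4gK^2w_R$.
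\end{proof}

\begin{claim}\label{cl:thin}
Suppose that $X$ contains every arc before $R$ of level greater than $\zeta_i$. If the call reaches Step~\ref{step:out}, then it returns every arc of $R$ of level greater than $\zeta_{i+1}$.
\end{claim}

\begin{proof}
In the model of Step~\ref{step:try}, all hidden arcs of level greater than $\zeta_i$ come after $R$, so they have capacity at most $w_R$. Apply Lemma~\ref{lem:compare}(b) to the flow of Step~\ref{step:ref}. At any node, the directions of $y^*$-reduced cost less than $-3n\zeta_i$ have total residual at most $11gK^2w_R$. Hence at most $22gK^2$ oriented arcs of $R$ at that node have such a reduced cost.

Let $e\in R$ have level greater than $P\zeta_i$. By~\eqref{eq:stars}, the values of $\delta$ at its ends have the same sign and magnitude greater than $P\zeta_i-3\eta$. Suppose they are negative, and let $p$ be the tail of $e$ in the orientation. By~\eqref{eq:offset} and~\eqref{eq:small}, an arc of $R$ oriented from $p$ to a non-deviator has reduced cost at most $\delta(p)+4\eta<-3n\zeta_i$. At most $2K$ arcs join $p$ to deviators. So $p$ has out-degree at most $\Delta$, and $e$ is returned. If the values are positive, the same argument bounds the in-degree of the head.
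\end{proof}

By induction, the hypothesis of Claim~\ref{cl:thin} holds in every call. So when a call splits and resets $\bar X$, this set contains every arc up to the end of $R$ of level greater than $\zeta_{i+2}$. Since $i\le h$, Claim~\ref{cl:try} shows that the second attempt succeeds.

Now consider any call that splits. By Claim~\ref{cl:try}, some link lies no later than the end of $R$, and after the interval of the call that most recently reset $\bar X$ (if there is one). Charge the split to this link. Calls at the same depth charge different links, so at most $K^2(h+1)$ calls split. Thus the algorithm does not abort, and Claim~\ref{cl:thin} for the first call proves Theorem~\ref{thm:sweep}.

\subsection{From Phases to an Optimal Flow}\label{sec:phases}

We now prove Theorem~\ref{thm:main}.

\paragraph{The Algorithm}
Perturb the instance as in Section~\ref{sec:prelim}, and repeat the following phase.
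\begin{enumerate}
\item Sample $T$ and the centers, and construct $X_0$. If it exceeds its $\tO(N)$ size bound, start a new phase.
\item Compute $X_1$ by Theorem~\ref{thm:scale}. Find the least $\eps_1$ for which the potentials $y$ returned by $\Solve(X_1)$ are $\eps_1$-optimal in $G$. If $\eps_1=0$, output a flow in $\F(y,0)$, together with the flows fixed earlier.
\item\label{step:search} To \emph{test} $j\in\{1,\dots,2L+1\}$, apply Theorem~\ref{thm:sweep} with $\zeta=\eps_1P^{-j}$. The test passes if there is no abort and the potentials returned by $\Solve(X_1\cup Y)$ are $P^2\zeta$-optimal in $G$. The index $j=0$ passes, with the potentials $y$. By binary search, find a passing $j$ such that $j=2L+1$ or $j+1$ does not pass.
\item Refine the potentials of this $j$ five times in $G$, obtaining $y$ and $\eps$. Fix each arc with $c^y_e>2n\eps$ at $0$, and each arc with $c^y_e<-2n\eps$ at $u_e$. Delete these arcs from $G$ and adjust the demands.
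\end{enumerate}

\paragraph{Correctness}
Whatever the random choices, the final potentials of a phase are $\eps$-optimal in $G$. By Lemma~\ref{lem:prox}, every optimal flow has the fixed values. So the output is always optimal.

\paragraph{Running-Time Analysis}
A phase takes expected time $n^{2+o(1)}$. With probability at least $1/2$, all the events assumed above hold. Then $\eps_1\le P^{2L+1}\eta$ by Lemmas~\ref{lem:solve} and~\ref{lem:prox}, so the algorithm stops if $\eta=0$.

Suppose $\eta>0$. By Theorem~\ref{thm:sweep} and the same two lemmas, every test with $\zeta\ge6\eta$ passes. Hence Step~\ref{step:search} ends with $\zeta\le6P\eta$, and the phase ends with $\eps\le6\eta/P^2<\eta/(3n)$. It therefore deletes all arcs with $|s^*_e|\ge\eta$. By the definition of $\eta$, their total weight is at least $K/20$.

Let $t(G)$ be the number of spanning trees of $G$, and consider
\[
\Phi=\ln t(G)+\sum_v\ln\deg v+|E(G)|/n .
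\]
Arcs with $s^*_e=0$ are never deleted, so $G$ stays connected and $0\le\Phi=O(n\log n)$. By the matrix-tree theorem and the concavity of $\ln\det$, $\Phi$ is a concave function of the arc multiplicities. Its partial derivative for arc $e$ is $\pi_e$. Deleting a set of arcs therefore lowers $\Phi$ by at least their total weight. So the expected number of phases is $O(n\log n/K)$, and the expected total time is $n^{2.9+o(1)}$.

Finally, here and in Section~\ref{sec:oracle}, numbers derived from the real inputs are only added, subtracted, compared, and multiplied or divided by integers of $O(\log n)$ bits. They are thus linear combinations of the inputs with coefficients of polynomial length, and the algorithm is strongly polynomial.

\section{Real Capacities and Small Costs in Almost-Linear Time}\label{sec:oracle}

This section proves Theorem~\ref{thm:oracle}, and its notation is independent of Sections~\ref{sec:model} and~\ref{sec:main}.

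Put the instance in standard form. Adding a constant to the costs of both arcs that enter each new node makes all costs positive. Add a root with arcs of large polynomial cost to and from every node; an optimal flow uses them only if the instance was infeasible. We thus have to minimize $c^\top x$ subject to $Bx=b$ and $x\ge0$, on a graph with $m$ arcs and integer costs in $[1,C]$, where $C=m^{O(1)}$. Every arc lies on a directed cycle of at most three arcs through the root.

\subsection{Preliminaries for the Interior Point Method}

Vectors are multiplied and divided entrywise. For positive vectors and $0<\theta\le1/4$, define
\[
\Psi(x)=c^\top x-\sum_e\ln x_e,\qquad D(x\|z)=\sum_e\varphi\Big(\frac{x_e}{z_e}\Big),\qquad d_\theta(x,z)=\sum_e\min\Big\{\theta,\Big|\ln\frac{x_e}{z_e}\Big|\Big\},
\]
where $\varphi(t)=t-1-\ln t$. Then $d_\theta$ is a metric, and
\begin{align}
\Psi(z)&=\Psi(x)+\nabla\Psi(x)^\top(z-x)+D(z\|x),\label{eq:breg}\\
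\|(x-z)/z\|_1&\le2d_\theta(x,z)+4D(x\|z)/\theta.\label{eq:norm}
\end{align}
For~\eqref{eq:norm}, note that $|t-1|\le2|\ln t|$ if $|\ln t|\le\theta$, and $\varphi(t)\ge\theta|t-1|/4$ otherwise. Call $x$ \emph{$\gamma$-centered} if $|\nabla\Psi(x)^\top\Delta|\le\gamma\|\Delta/x\|_1$ for all circulations $\Delta$.

\begin{theorem}[{\cite[Section 3, Theorem 3.8]{CKL24}}]\label{thm:ds}
There are $\alpha_0=m^{o(1)}$ and a deterministic data structure, with parameters $\kappa,\Gamma,\sigma\in[m^{-o(1)},1]$, that maintains an implicit flow on a dynamic graph with polynomially bounded lengths $\ell$, inverse lengths, and gradients $\mathbf g$. A query either adds a circulation $\Delta$ with $\|\ell\Delta\|_1=\Gamma$ and $\mathbf g^\top\Delta\le-\kappa\Gamma$, or certifies that $|\mathbf g^\top\Delta|\le\alpha_0\kappa\|\ell\Delta\|_1$ for all circulations. An edge is reported whenever its flow has changed by $\sigma/\ell_e$ since its last report. Initialization takes $m^{1+o(1)}$ time. Each operation takes amortized time $m^{o(1)}$, including its reports.\footnote{The solver interface in~\cite{CKL24} lists insertions and updates of reported edges. We also update or delete other edges, and read single flow values. The min-ratio cycle structure behind that interface is fully dynamic and the flow is stored in dynamic trees, so these operations have the same cost.}
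\end{theorem}

We use it as in~\cite{CKL22,CKL24}. Keep approximations $\bar x$ of $x$ with relative error much smaller than $\kappa$, and supply $\ell=1/\bar x$ and $\mathbf g=c-1/\bar x$. Let $\alpha=4\alpha_0$ and $\kappa=\gamma/(2\alpha_0)$. A \emph{descent} adds circulations $\Delta$ with $m^{-o(1)}\le\|\Delta/x\|_1\le\kappa/10$ until a certificate is returned, at which point $x$ is $\gamma$-centered. By~\eqref{eq:breg}, each step lowers $\Psi$ by at least $(\gamma/\alpha)\|\Delta/x\|_1$.

All flows will stay between $m^{-O(1)}$ and $m^{O(1)}$, so polylogarithmic precision suffices. The upper bound holds because $\Psi$ and $Bx$ will be polynomially bounded, and every directed cycle will have cost at least $m^{-O(1)}$. For the lower bound, whenever some $\bar x_e<1/(20\|c\|_\infty)$, we take the next step along the short directed cycle through $e$. Such a step satisfies the same guarantee.

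\subsection{Competing with a Nearby Flow}

A plain descent may wander far even when a good flow is nearby. The following procedure does not.

\begin{lemma}\label{lem:release}
Let $m^{-o(1)}\le\theta\le1/4$ and $\gamma=\theta^2$. Starting from the current flow $a$, procedure $\Release$ reaches a $\gamma$-centered $x$ with $Bx=Ba$ in amortized time $(\mu+1)m^{o(1)}$, for some $\mu\ge d_\theta(a,x)/4$. For every $z>0$ with $Bz=Ba$,
\[
\Psi(x)+\frac\gamma\alpha\mu\ \le\ \Psi(z)+2\theta\max\{\Psi(a)-\Psi(z),0\}+2\gamma\|(a-z)/z\|_1 .
\]
\end{lemma}

\begin{proof}
Write $x=a+f/W$, starting with $f=0$ and $W=\theta$. A descent step $\Delta$ adds $W\Delta$ to $f$. While the data structure certifies that $x$ is centered, raise $W$ continuously with $f$ fixed. When an approximation $\bar x_e$ has to be refreshed, refresh it and resume the descent. Stop when $W=1$ and $x$ is centered. Let $\mu$ be the sum of $W\|\Delta/x\|_1$ over all steps.

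The steps lower $W\Psi(x)$ by at least $\gamma\mu/\alpha$ in total. Let $z'=\theta a+(1-\theta)z$ and $\beta_e=\gamma|a_e-z'_e|/z'_e$. Then $\beta_e\le\theta$ and $\beta_e\le\gamma|a_e-z_e|/z_e$. While $W$ rises, the derivative of $W\Psi(x)$ is
\begin{align*}
\Psi(x)+\nabla\Psi(x)^\top(a-x)
&=\Psi(z')-D(z'\|x)+\nabla\Psi(x)^\top(a-z')\\
&\le\Psi(z')+\sum_e\Big(\beta_e\frac{z'_e}{x_e}-\varphi\Big(\frac{z'_e}{x_e}\Big)\Big)
\le\Psi(z')+2\sum_e\beta_e .
\end{align*}
Here we used that $x$ is centered, and that $\max_t(\beta t-\varphi(t))=-\ln(1-\beta)\le2\beta$. Integrating gives $\Psi(x)+\gamma\mu/\alpha\le\theta\Psi(a)+(1-\theta)\Psi(z')+2\sum_e\beta_e$. The stated inequality follows by convexity.

As long as $|f_e|\le\theta a_e$ we have $x_e\le2a_e$, so a step changes $f_e/a_e$ by at most $2W|\Delta_e|/x_e$. Hence $\sum_e\min\{\theta,|f_e|/a_e\}\le2\mu$, which gives $d_\theta(a,x)\le4\mu$.

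The data structure stores $a+f$, with a reporting precision finer by a factor $\theta$. A second copy, which replays the operations only after the call, supplies the entries of $a$. An arc that is not reported during the call needs no refreshing. For each reported arc, a heap holds the value of $W$ at which $x_e$ will have drifted enough to need refreshing. Raising $W$ only decreases $|\ln(x_e/a_e)|$, so the total relative drift is at most the total relative movement of the steps, which is $O(\mu/\theta)$. The time bound follows.
\end{proof}

\subsection{Injecting a Sparse Demand}

Fix integral optimal potentials for the demands $b$, and let $s$ be their reduced costs. The root arcs imply $0\le s\le3C$. These bounds will also hold on the arcs added later. Define
\[
\E(x)=s^\top x-\sum_e\ln x_e .
\]
It differs from $\Psi$ by a function of $Bx$, and is used only in the analysis. A $\frac12$-centered flow has $x_e\ge1/(6C)$, as one sees by testing the short cycle through $e$. We say that a quantity is \emph{negligible} if it is at most $m^{-c_0}$ for a sufficiently large constant $c_0$.

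\begin{lemma}\label{lem:inject}
There is $\gamma_2=m^{-o(1)}$ for which the following holds. Given the current $\gamma_2$-centered flow $x^0$ and a polynomially bounded demand $d$ on $k\ge1$ nodes, one can reach a $\gamma_2$-centered $x$ such that $Bx-Bx^0-d$ is negligible. Let $h\ge0$ be any polynomially bounded flow with $Bh=d$ and $s^\top h\le1/2$, and put
\[
Q=k+\|h/x^0\|_1,\qquad U=\E(x^0)-\E(x)+1 .
\]
Then $\|h/x\|_1\le(16\alpha+2)U+Q/8$, and the amortized time is $(Q+U)m^{o(1)}$.
\end{lemma}

\begin{proof}
\emph{Routing.} Join each node in the support of $d$ to the root by two opposite auxiliary arcs. Route $d$ on them with flows in $[w,2w]$, where $w=\|d\|_\infty$. Let $\theta=\exp(-\sqrt{\ln m\ln\alpha})$. Let $r^j$ equal $x^0$ on ordinary arcs and $\theta^jw$ on auxiliary arcs. For $j=1,\dots,p$, call $\Release$ with the costs $1/r^j$. For these costs, $\Psi(\cdot)$ equals $D(\cdot\|r^j)$ up to a constant.

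These calls use a second instance of the data structure. Its gradients are zero on ordinary arcs that have not been refreshed since the routing began. For the other arcs we read $x^0_e$ from a delayed copy.

Let $a$ be the flow before call $j$, and put $V=Q+D(a\|r^{j-1})+\theta^2d_\theta(a,r^{j-1})$. Initially $V=O(Q)$. From $\varphi(t/\theta)\le\varphi(t)+t/\theta$ and $t\le2\varphi(t)+2$, we get $D(a\|r^j)=O(V/\theta)$. Also $d_\theta(a,r^j)=O(V/\theta^2)$. Take $z=r^j+h$. Then $Bz=Ba$ and $D(z\|r^j)\le Q$, and~\eqref{eq:norm} gives $\|(a-z)/z\|_1=O(V/\theta^2)$. By Lemma~\ref{lem:release}, the result $a'$ of the call satisfies
\[
D(a'\|r^j)+\theta^2\mu/\alpha=O(V),\qquad d_\theta(a',r^j)\le d_\theta(a,r^j)+4\mu .
\]
So each call multiplies $V$ by $O(\alpha)$.

Choose $p=O(\log m/\log(1/\theta))$ large enough. Then $O(\alpha)^p=m^{o(1)}$, and the final auxiliary flows, being $O(\theta^pwV)$, are negligible. Delete the auxiliary arcs. By~\eqref{eq:norm}, the resulting flow $a$ satisfies
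\[
\|(a-x^0)/x^0\|_1\le\Upsilon Q,\qquad D(a\|x^0)\le\Upsilon Q
\]
for a fixed $\Upsilon=m^{o(1)}$ with $\Upsilon\ge2$. The time so far is $Qm^{o(1)}$.

\emph{Recentering.} Call $\Release$ with the true costs, $\theta_2=1/(2000\alpha\Upsilon)$ and $\gamma_2=\theta_2^2$, and let $x$ be the result. Add negligible flows on root arcs to $h$, obtaining $h'\ge h$ such that $z=x^0+h'$ has $Bz=Ba$. Then $s^\top h'\le1$, so $\E(z)\le\E(x^0)+1$. We have $\|(a-z)/z\|_1\le\|(a-z)/x^0\|_1\le2\Upsilon Q$. Since $x^0$ is centered, \eqref{eq:breg} gives $\Psi(a)-\Psi(z)\le3\Upsilon Q$. Lemma~\ref{lem:release} now yields
\begin{equation}\label{eq:mu}
\gamma_2\mu/\alpha\le U+10\theta_2\Upsilon Q ,
\end{equation}
which bounds the time.

Apply~\eqref{eq:breg} to $\E$ at $x$, and write $x^0-x=(z-x)-h'$. Since $x$ is centered and $\nabla\E(x)=s-1/x$,
\[
U\ \ge\ (1-\gamma_2)\|h'/x\|_1+D(x^0\|x)-\gamma_2\|(x^0-x)/x\|_1\ \ge\ \tfrac12\|h/x\|_1-2\gamma_2d_{\theta_2}(x^0,x),
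\]
where the last step uses~\eqref{eq:norm}. Finally, $d_{\theta_2}(x^0,x)\le2\Upsilon Q+4\mu$. Substituting this and~\eqref{eq:mu} proves the bound on $\|h/x\|_1$.
\end{proof}

\subsection{From Injections to an Exact Flow}

\paragraph{The Algorithm}
We maintain a forest $F$, initially empty. Its components are called \emph{clusters}, and each has a representative node. Start with $x_e=1/C$ on all arcs, and descend to a $\gamma_2$-centered flow. While $\beta=\max_A|b(A)|$, taken over the clusters $A$, is positive, perform the following round.
\begin{enumerate}
\item Let $d$ place the demand $6m^3b(A)/\beta$ at the representative of each cluster $A$, rounded with negligible error. Clusters for which $|b(A)|/\beta$ is negligible get $0$, and the others, found using a heap, are \emph{active}. The root absorbs the rounding error.
\item For $j=0,\dots,J$, where $J=O(\log m)$ is large enough, inject $2^{j-J}d$ by Lemma~\ref{lem:inject}.
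\item While an arc $e$ between different clusters has $\bar x_e\ge m^2$, add it to $F$, and insert a reverse arc of cost $-c_e+m^{-10}$ and flow $1$. Then descend to a $\gamma_2$-centered flow.
\end{enumerate}
The real inputs are used only to maintain the cluster demands and to compute $O(\log m)$ bits of their ratios, which is done by comparisons.

\paragraph{Running-Time Analysis}
After a round, the net inflow into each cluster $A$ is $\omega b(A)$ up to an error of $m+1$, where $\omega\ge6m^3/\beta$ is the total multiple of $b$ injected so far. Every arc between clusters carries at most $2m^2$. Hence $|b(A)|\le\beta/2$. Since $\beta$ halves in each round, a cluster is active in $O(\log m)$ rounds. Only $O(m)$ clusters ever exist, so the support sizes $k$ of the demands sum to $O(m\log m)$ over all rounds.

\begin{claim}\label{cl:tight}
Every arc added to $F$ has $s_e=0$, and the algorithm takes time $m^{1+o(1)}$.
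\end{claim}

\begin{proof}
Suppose the first statement holds at the start of a round, so that all reverse arcs have $s=m^{-10}$. Scale an optimal flow by $6m^3/\beta$. Move its demands to the representatives, using $F$ and the reverse arcs, then cancel directed cycles, and correct the rounding on root arcs. This gives $h\ge0$ with $Bh=d$, entries $O(m^4)$, and $s^\top h\le1/2$.

Apply Lemma~\ref{lem:inject} to injection $j$ with the flow $2^{j-J}h$, and call its quantities $Q_j$ and $U_j$. Then $Q_0\le k+1$, and
\[
Q_{j+1}\le k+(32\alpha+4)U_j+Q_j/4\qquad(0\le j\le J),
\]
where $Q_{J+1}=0$. Summing these inequalities gives
\[
0\le\tfrac34\sum_jQ_j\le(J+2)(k+1)+(32\alpha+4)\sum_jU_j .
\]
So the injections of the round raise $\E$ by at most $O(Jk)$. The time of the round is $m^{o(1)}$ times the sum of $O(Jk)$, the number of new arcs, and the net decrease of $\E$.

Initially $\E=O(m\log m)$, and a new arc adds $m^{-10}$ to it. Flows are polynomially bounded, so $s^\top x\le\E(x)+O(m\log m)=O(m\log^2m)$ after the injections of every round. An original arc with $\bar x_e\ge m^2$ thus has $s_e<1$, and so $s_e=0$ by integrality. Finally, $\E\ge-O(m\log m)$ at all times, so the running times telescope to $m^{1+o(1)}$.
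\end{proof}

\paragraph{Correctness}
To recover the flow we first make the optimum unique, as in~\cite{GSW12}. Before running the algorithm, replace each $c_e$ by $m^5c_e+r_e$, with independent uniform $r_e\in\{1,\dots,m^3\}$. An optimum for the new costs is optimal for the old ones. Distinct vertices of the feasible region have distinct supports. So if the optimum is not unique, some arc $e$ is used by one optimum and not by another. Given the other costs, this happens for at most one value of $r_e$, since for any larger value no optimum uses $e$. Thus with probability at least $1-m^{-2}$ there is a unique optimum $x^*$, and its support is a forest.

The execution does not depend on the potentials chosen in the analysis. By Claim~\ref{cl:tight}, the arcs of $F$ therefore have reduced cost zero under all integral optimal potentials, and hence under all optimal potentials. By strict complementarity, $F$ lies in the support of $x^*$. At termination every cluster has demand zero, so there is a unique signed flow on $F$ that meets the demands. This flow and $x^*$ are supported on a common forest, so they are equal, and we compute $x^*$ by additions.

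It remains to run negative-weight shortest paths~\cite{BNW22} on the residual graph with the original integer costs, in expected near-linear time. This returns integral optimal potentials. If the flow is not nonnegative or a negative cycle is found, we repeat with new $r_e$. This proves Theorem~\ref{thm:oracle}.

\section{Conclusion}

We have shown that a minimum-cost flow with arbitrary real data can be computed in $n^{2.9+o(1)}$ expected time, which answers Open Question~\ref{oq:main}. The exponent reflects three losses: there may be $K^2$ links for $K$ deviators, the model is solved from scratch after each one, and the star structure is a crude way to cluster a graph. The model also gives no gain on sparse graphs, where our bound is the $nm^{1+o(1)}$ of Lemma~\ref{lem:trees}.

\begin{openq}
Can minimum-cost flow be solved in strongly polynomial time $n^{2+o(1)}$, or even $m^{1+o(1)}$?
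\end{openq}

We also do not settle the main question of~\cite{AKT21} for unrestricted weights. The Gomory--Hu algorithm with Theorem~\ref{thm:oracle} builds a cut-equivalent tree in time $nm^{1+o(1)}$, which is still cubic on dense graphs.

\end{document}
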